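\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\operatorname{div}}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{\bf Finite-time blow-up with bounded density for the 3D full compressible Navier-Stokes equations with vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct strong solutions of the full compressible Navier-Stokes equations in $\R^3$ whose velocity and temperature blow up in finite time while the density stays bounded. The gas is ideal, the coefficients are constant, and there is no external force. Every adiabatic exponent $\gamma>1$ and all physical viscosities are allowed, provided the heat conductivity is positive and small compared with $2\mu+\lambda$. The mass and the energy are finite, and the initial density vanishes at one point only. Thus the blow-up criteria in terms of the density, known for isentropic flows, do not extend to the full system. This answers a question of Wen and Zhu in the negative, and shows that the temperature cannot be dropped from the criterion proposed by Nash when vacuum is allowed. The singularity is produced by an infinite sequence of collisions between thin concentric shells of gas.
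\end{abstract}

\tableofcontents

\section{Introduction}

A viscous, heat-conducting ideal gas in $\R^3$ is governed by
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\di(\rho u)=0,\\
\rho u_t+\rho u\cdot\nabla u+\nabla P=\mu\Delta u+(\mu+\lambda)\nabla\di u,\\
C_0(\rho\theta_t+\rho u\cdot\nabla\theta)+P\di u=Q(u)+\kappa\Delta\theta .
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$. The pressure and the viscous heating are
\[
P=(\gamma-1)C_0\rho\theta,\qquad Q(u)=\frac\mu2|\nabla u+(\nabla u)'|^2+\lambda(\di u)^2 .
\]
The coefficients are constants, with $\gamma>1$, $C_0>0$, $\kappa>0$ and
\begin{equation}\label{phys}
\mu>0,\qquad 2\mu+3\lambda\ge0 .
\end{equation}

Cho and Kim \cite{CK} proved that \eqref{NS} has a unique local strong solution even if the initial density vanishes somewhere. It is natural to ask which quantity becomes infinite when such a solution breaks down. Nash \cite{Nash} proposed in 1958 that a flow should remain regular as long as its density and temperature remain finite. After the results of \cite{FJO,SWZ2,WZ}, which need a relation between $\mu$ and $\lambda$, this was proved under \eqref{phys} alone by Feireisl, Wen and Zhu \cite{FWZ}.

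For isentropic flows one quantity suffices. If $\lambda/\mu$ is not too large, every singularity is a concentration of mass \cite{HLX,SWZ1}, and Wen and Zhu \cite{WZ} showed that even a Lebesgue norm of the density with finite exponent must blow up. They left open whether the same holds for \eqref{NS}.

The known examples are consistent with a positive answer. In the isentropic implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} and of Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}, the density tends to infinity. The same is true of the implosions for \eqref{NS} recently constructed by Gu and Huang \cite{GH} for suitable $\gamma<1+2/\sqrt3$. Xin's theorem \cite{Xin} for compactly supported densities is proved by contradiction and does not describe the breakdown. Radial backward self-similar solutions of \eqref{NS} were excluded under smallness or integrability assumptions by Germain, Iwabuchi and L\'eger \cite{GIL}.

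We show that the answer is nevertheless negative: a heat-conducting gas can focus energy at a point without concentrating mass. To our knowledge, this is the first example of blow-up for \eqref{NS} in which the density is shown to remain bounded.

\section{Main results}

\subsection{Notations}

(i) $L^p$, $W^{1,p}$ and $H^1$ are the usual spaces, $D^{2,p}=\{h\in L^1_{\rm loc}:\nabla^2h\in L^p\}$, $D^2=D^{2,2}$ and $D_0^1=\{h\in L^6:\nabla h\in L^2\}$.

(ii) $\dot h=h_t+u\cdot\nabla h$. Time integrals of functions of $(x,t)$ are taken along particle paths.

(iii) For radial functions, $r=|x|$, $dV=r^2dr$ and $\int h=\int h\,dV$. Their $L^2$ norms refer to $dV$ unless another measure is indicated.

(iv) $X\sim Y$ means $cY\le X\le CY$.

\subsection{Full compressible N-S: blow-up with bounded density}

We consider \eqref{NS} with
\begin{equation}\label{IC}
(\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\theta_0),\qquad (\rho,u,\theta)\to0\ \text{ as }|x|\to\infty,
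\end{equation}
and with data that satisfy, for some $h_1,h_2\in L^2$,
\begin{equation}\label{comp}
\mu\Delta u_0+(\mu+\lambda)\nabla\di u_0-\nabla P_0=\sqrt{\rho_0}\,h_1,\qquad
\kappa\Delta\theta_0+Q(u_0)=\sqrt{\rho_0}\,h_2 .
\end{equation}
We use the class of solutions of \cite{CK,WZ}, with the largest Sobolev exponent allowed there.

\begin{definition}[Strong solution]\label{def}
A strong solution on $[0,T]$ is a triple that satisfies \eqref{NS} almost everywhere, satisfies \eqref{IC}, and has the regularity
\begin{gather*}
0\le\rho\in C([0,T];L^1\cap H^1\cap W^{1,6}),\qquad \rho_t\in C([0,T];L^2\cap L^6),\\
(u,\theta)\in C([0,T];D_0^1\cap D^2)\cap L^2(0,T;D^{2,6}),\\
(u_t,\theta_t)\in L^2(0,T;D_0^1),\qquad \sqrt\rho\,(u_t,\theta_t)\in L^\infty(0,T;L^2).
\end{gather*}
\end{definition}

\begin{theorem}\label{main}
Let $\gamma>1$ and $\frac34<\delta<1$. There is $k_0=k_0(\gamma,\delta)>0$ with the following property. If \eqref{phys} holds and
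\begin{equation}\label{Pr}
0<\kappa\le k_0\,C_0\,(2\mu+\lambda),
\end{equation}
then there are spherically symmetric data satisfying \eqref{comp} such that:

{\rm(i)} $u_0\in C_c^\infty$, and $\theta_0\in D_0^1\cap D^2$ is smooth and positive. The density $\rho_0$ is smooth and positive on $\R^3\setminus\{0\}$, and $\rho_0\in W^{1,q}(\R^3)$ for $1\le q<3/(1-\delta)$.

{\rm(ii)} The strong solution has a finite maximal existence time $T^*$, and
\begin{equation}\label{rhobd}
\rho(x,t)\le C\min\{1,|x|^\delta\}\qquad\text{on }\R^3\times[0,T^*).
\end{equation}

{\rm(iii)} For every ball $B$ centered at the origin and all $t$ close to $T^*$,
\begin{equation}\label{rates}
\|u(t)\|_{L^\infty(B)}\ge c\,(T^*-t)^{-\frac{1+\delta}{2+\delta}},\qquad
\|\theta(t)\|_{L^\infty(B)}\ge c\,(T^*-t)^{-\frac{2+2\delta}{2+\delta}} .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{rhobd} and conservation of mass, every norm $\|\rho(t)\|_{L^p}$, $1\le p\le\infty$, stays bounded. In the normalization of \cite{WZ}, where $\gamma=2$ and $C_0=\kappa=1$, condition \eqref{Pr} says that $2\mu+\lambda$ is large. The ratio $\lambda/\mu$ is free, so no assumption on this ratio can restore a criterion in terms of these norms.
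\end{remark}

\begin{remark}
System \eqref{NS} is invariant under
\begin{equation}\label{scale}
(\rho,u,\theta)\mapsto\Big(\frac{\tau}{L^2}\rho,\ \frac L\tau u,\ \frac{L^2}{\tau^2}\theta\Big)\Big(\frac xL,\frac t\tau\Big),\qquad L,\tau>0 .
\end{equation}
Taking $\tau=L^{5/2}$ and $L$ small, we can make the mass, the total energy and $\sup_{x,t}\rho$ arbitrarily small at the same time.
\end{remark}

\begin{remark}
The constant $k_0$ given by the proof is very small. The proof also needs the vacuum point, and $\rho_0$ is not Lipschitz there. We do not know whether blow-up with bounded density occurs for every $\kappa>0$, or for smooth positive densities. We make no claim of stability.
\end{remark}

For comparison, $T^*<\infty$ is known to force each of the following quantities to be infinite on $(0,T^*)$.

$\bullet$ Huang-Li-Xin \cite{HLX} and Sun-Wang-Zhang \cite{SWZ1} (isentropic flows, $\lambda<7\mu$): $\|\rho\|_{L^\infty_tL^\infty_x}$.

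$\bullet$ Wen-Zhu \cite{WZ} (isentropic flows, $\lambda<\frac{29}3\mu$): $\|\rho\|_{L^\infty_tL^{p}_x}$ for a large finite $p$.

$\bullet$ Wen-Zhu \cite{WZ} (full system, $\lambda<3\mu$): $\|\rho\|_{L^\infty_tL^\infty_x}+\|\theta\|_{L^\infty_tL^\infty_x}$.

$\bullet$ Huang-Li \cite{HL} (full system): $\|\rho\|_{L^\infty_tL^\infty_x}+\|u\|_{L^s_tL^p_x}$, where $\frac2s+\frac3p\le1$ and $p>3$.

$\bullet$ Feireisl-Wen-Zhu \cite{FWZ} (full system): $\|\rho\|_{L^\infty_tL^\infty_x}+\|\theta\|_{L^s_tL^p_x}$, where $\frac2s+\frac3p\le2$ and $p>\frac32$.

\noindent By Theorem \ref{main}, the second term cannot be removed from any of the last three.

\medskip
The proof has four ingredients.

(1) The gas consists of thin heavy shells at radii $\ell^j$, with mass ratio $a<1$, separated by light gas. One shell is thrown inward. The light gas in front of it is heated by viscosity and then acts as a spring, so that the collision with the next shell is almost elastic. The speed is multiplied by $2/(1+a)$. The Reynolds number, which is mass times speed over radius squared, is unchanged if
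\[
\frac{2a}{1+a}=\ell^2 .
\]
For $\ell$ near $1$ this gives $a\approx\ell^4$. So the speed grows from shell to shell, while the density is multiplied by $a/\ell^3<1$. The idea of focusing energy with alternating heavy and light layers is due to Zababakhin \cite{Z2}; see also his discussion of dissipation in \cite{Z1}.

(2) We reduce the flow to ordinary differential equations for the shells by means of the effective viscous flux (cf.\ Hoff \cite{Hoff}). It is essential that all losses be polynomial in the Reynolds number $\La$, although the time integral of the pressure is of order $\La$. For this we use a weighted energy for the gradients of $\theta$ and $1/\rho$.

(3) The inner shells must survive all earlier collisions, and heat conduction is not a small effect for them. We show that each shell damps the disturbance by a power of $\La$. Near the center we also integrate the momentum equation in time, as Kazhikhov and Shelukhin \cite{KS} did in one dimension.

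(4) The Reynolds number must stay near $\La$ through infinitely many collisions. We select the masses by a fixed point theorem. Topological selection of data is a standard device in blow-up constructions; see for instance \cite{MRRS}.

\section{Proof of Theorem \ref{main}}

We use the following known results.

\begin{lemma}[\cite{CK,HL}]\label{known}
Let $0\le\rho_0\in L^1\cap H^1\cap W^{1,6}$, $(u_0,\theta_0)\in D_0^1\cap D^2$ and $\theta_0\ge0$, and assume \eqref{comp}. There is a unique strong solution on a maximal interval $[0,T^*)$, and $\theta\ge0$. If $T\le T^*$ and
\[
T+\sup_{t<T}\big(\|\rho\|_{L^\infty}+\|u\|_{L^6}\big)\le M<\infty,
\]
then $T<T^*$. Moreover, the norms in Definition \ref{def} are then bounded in terms of $M$, the coefficients, the above norms of the data and $\|(h_1,h_2)\|_{L^2}$.
\end{lemma}

The continuation statement is \cite[Theorem 1.2]{HL}. The bound is the a priori estimate of \cite[Section 3]{HL} by which that theorem is proved. The data enter it only through the initial values of the estimated norms.

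\subsection{The radial equations and the initial data}

We divide $\rho,\mu,\lambda,\kappa$ by $2\mu+\lambda$, so that $2\mu+\lambda=1$ and $0<\mu\le\frac34$. Put $e=C_0\theta$, $\alpha=\gamma-1$ and $k=\kappa/C_0$. Then $P=\alpha\rho e$, and \eqref{Pr} reads $k\le k_0$. By uniqueness, spherical symmetry is preserved. From now on $u$ is the radial velocity, and
\[
v=\frac1\rho,\quad z=\frac ur,\quad w=u_r+2z,\quad g=P-w,\quad N=2zw-3z^2=\frac{(ru^2)_r}{r^2},\quad \Gamma=\alpha k\Delta e .
\]
Thus $w$ is the divergence of the velocity, $-g$ is the effective viscous flux, and $Q=w^2-4\mu N$. The equations become
\begin{equation}\label{rad}
\dot v=vw=\alpha e-gv,\qquad \dot u=-vg_r,\qquad \rho\dot e-k\Delta e=F:=-gw-4\mu N .
\end{equation}
Since $\dot w=r^{-2}(r^2\dot u)_r-w^2+2N$, they imply
\begin{align}
\dot P&=-w(P+\alpha g)-4\alpha\mu N+\Gamma,\label{Peq}\\
\dot g&=r^{-2}(r^2vg_r)_r+\Gamma+f,\qquad f:=-\gamma gw-(2+4\alpha\mu)N.\label{geq}
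\end{align}
A particle is labeled by its initial radius $\xi$, or by its mass coordinate $m$, where $dm=\rho\,dV=\rho_0\xi^2d\xi$. Sets and cutoffs defined in terms of $\xi$ move with the gas. For such cutoffs $\phi,\chi$, integration by parts gives
\begin{align}
\frac d{dt}\int\phi g^2+2\int\phi vg_r^2&=-2\int v\phi_rgg_r-2\alpha k\int e_r(\phi g)_r+\int\phi(wg^2+2gf),\label{Eg}\\
\frac d{dt}\int\phi\rho e^2+2k\int\phi e_r^2&=-2k\int\phi_ree_r+2\int\phi eF,\label{Ee}\\
k\frac d{dt}\int\chi^2e_r^2&\le Ck\int\chi^2(|w|+|z|)e_r^2+C\int v(\chi^2F^2+k^2\chi_r^2e_r^2).\label{Er}
\end{align}
For \eqref{Er}, multiply the last equation in \eqref{rad} by $\chi^2\dot e$. These computations and those below are valid for strong solutions, which satisfy $\nabla u\in L^2_tL^\infty_x$, $(\dot u,\dot e)\in L^2_tD_0^1$ and $\dot g\in L^2_tL^2_x$.

\medskip\noindent{\bf Parameters.} Let $y=(y_j)_{j\ge n_0}$ be a sequence in $[-1,1]$, and put $y_j=0$ for $j<n_0$. Define mass ratios $a_j$ and masses $M_j$ by
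\begin{equation}\label{aj}
\frac{2a_j}{1+a_j}=\ell^2(1+\varepsilon y_j),\qquad M_0=1,\qquad M_{j+1}=a_jM_j .
\end{equation}
For $y_j=0$ we have $a_j=\ell^2/(2-\ell^2)>\ell^4$, and $\log a_j/\log\ell\to4$ as $\ell\to1$. We can therefore fix $\ell\in(0.9,1)$, and then a small $\varepsilon>0$, such that
\begin{equation}\label{arange}
\ell^4<a_j<\ell^{3+\delta}\qquad\text{for all }y_j\in[-1,1].
\end{equation}
Next we choose, in this order, large numbers $A,S,K$ and a large even integer $J$. Given a sufficiently small $k$, we define $\La$ and $\sigma$ by
\[
k=\La^{-K},\qquad \sigma=\La^{-S}.
\]
Last we choose a large integer $n_0$ and a small $\iota>0$.

The constants $c,C$ depend only on $\gamma$ and $\delta$. A subscript, as in $C_A$, $C_K$ or $C_J$, allows dependence on that parameter and on the earlier ones. Constants $C_*$ may also depend on $\La$. None of them depends on $n_0$, $\iota$, $y$ or the index of a shell. We write
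\[
X\preceq Y\quad\text{if}\quad X\le\La^{C_A}Y,
\]
and $o(1)$ denotes a quantity that tends to zero as $\La\to\infty$, with the same uniformity. We take $S$ so large that $\La^{C_A+1}\sigma^{1/100}\le1$ for the finitely many $C_A$ that occur.

\medskip\noindent{\bf The data.} Define the shells, the gaps and the annuli by
\begin{gather*}
\cS_j=\{|\ell^{-j}\xi-1|\le\sigma\},\qquad \cG_j=\{(1+\sigma)\ell^{j+1}\le\xi\le(1-\sigma)\ell^j\},\\
\cA_j=\{\ell^{j+1}\le\xi\le\ell^j\},\qquad \cA_j^p=\bigcup_{|i-j|\le p}\cA_i .
\end{gather*}
Fix a nonzero even function $0\le\zeta\in C_c^\infty(-1,1)$. Fix a smooth $0\le\psi\le1$ that equals $1$ on $[\ell^{1/2},\ell^{-1/2}]$ and is supported in $[\ell^{3/4},\ell^{-3/4}]$. Let
\[
\varrho(s)=c_\sigma\Big(\frac1\sigma\zeta\Big(\frac{s-1}\sigma\Big)+\sigma\psi(s)\Big),\qquad\text{with }\int_{1-\sigma}^{1+\sigma}\varrho(s)s^2ds=1,
\]
so that $c_\sigma\sim1$. Let $\rho_{\rm out}$ be smooth, zero for $\xi\le\ell^{-1/4}$, positive for larger $\xi$, and equal to $\xi^{-4}$ for $\xi\ge2$. We set
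\begin{equation}\label{data}
\rho_0=\rho_{\rm out}+\sum_{j\ge0}M_j\ell^{-3j}\varrho(\ell^{-j}\xi),\qquad
u_0=-\frac{L_{n_0}}{\tau_{n_0}}\psi(\ell^{-n_0}\xi),\qquad e_0=\frac{\iota}{\sqrt{1+\xi^2}} .
\end{equation}
The numbers $L_{n_0}$ and $\tau_{n_0}$ are determined by $\rho_0$ in \eqref{units} below. The shell $\cS_j$ has mass $M_j$, and the gap $\cG_j$ has mass $\sim\sigma M_j$. By \eqref{arange},
\[
c\sigma\xi\le\rho_0\le C\sigma^{-1}\xi^\delta\quad(\xi\le1),\qquad |\xi\rho_0'|\le C\sigma^{-3}\rho_0\quad(\xi>0).
\]
These bounds, the decay of $\rho_0$ and the formula $\Delta e_0=-3\iota(1+\xi^2)^{-5/2}$ give Theorem \ref{main}(i) and \eqref{comp}. The norms of the data in Lemma \ref{known} are bounded uniformly in $y$.

\subsection{The a priori assumptions}

To the solution we attach the functions of time
\begin{gather*}
R_j=\frac1{M_j}\int_{\cS_j}r\,dm,\qquad U_j=\dot R_j,\qquad d_j=R_j-R_{j+1},\qquad V_j=\frac{R_j^3-R_{j+1}^3}3,\\
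E_j=\int_{\cG_j}e\,dm,\qquad p_j=\frac{\alpha E_j}{V_j},\qquad g_j=p_j-\frac{\dot V_j}{V_j}.
\end{gather*}
Let $\bar g$ and $\bar p$ be the continuous functions that equal $g_j$ and $p_j$ on each $\cG_j$ and are affine in $m$ on each shell.

Put $t_n=0$ for $n\le n_0$, and define inductively
\begin{equation}\label{units}
s_j=t_{j-J},\qquad L_j=R_j(s_j),\qquad \tau_j=\frac{M_j}{\La L_j},\qquad
t_{n+1}=\inf\{t>t_n:R_{n+1}(t)=\sqrt\ell L_{n+1}\},
\end{equation}
where $n\ge n_0$ and $\inf\emptyset=\infty$. We call $[t_n,t_{n+1}]$ \emph{stage $n$}. It will contain the collision of $\cS_n$ with $\cS_{n+1}$. To work in \emph{$j$-units} means to take $L_j$ and $\tau_j$ as the units of length and time, according to \eqref{scale}. The equations are unchanged, $P,g,w,z$ are measured in units of $1/\tau_j$, and $\cS_j$ has mass $\La$. Let $\beta_n$ be the value of $-U_n(t_n)$ in $n$-units. Thus $\beta_{n_0}=1$.

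Fix $n\ge n_0$ and $T<T^*$ with $t_n\le T\le t_{n+1}$. All statements below refer to times $t\le T$. In particular, stage $n$ is cut off at $T$, and the condition $t\le t_j$ is void for $j>n$. Put $I_j=[s_j,T]$ and $c_0=(1-\sqrt\ell)/4$. We assume that
\begin{equation}\label{beta}
|\beta_i-1|\le\varepsilon\qquad(n_0\le i\le n),
\end{equation}
and that the following five conditions hold.

\medskip\noindent{\bf(H1)} For $9\le j\le n+J$ we have $|L_j/L_{j-1}-\ell|\le\La^{-1/2}$. On $I_j$, in $j$-units, $|U_j|\le2$ and $\frac12\le R_j\le2$. Also $d_j\ge c_0$ for $t\le t_j$ and, if $j<n$, for $t\ge t_{j+1}$. Stage $i$ has length at most $\tau_i$, and at least $c_0\tau_i$ if $i<n$.

\medskip
By \eqref{arange} and (H1), the units for consecutive indices are comparable, and
\begin{equation}\label{tau}
\frac{\tau_j}{\tau_{j-1}}\le\min\Big\{\ell,\frac{L_j}{L_{j-1}}\Big\}^{2+\delta},\qquad T-t_i\le C\tau_i,\qquad |I_j|\le C_J\tau_j .
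\end{equation}
During a stage $i$ with $|i-j|\le5$ let $\omega_j=\max\{1,c_0/d_i\}$, with $d_i$ in $i$-units. At all other times let $\omega_j=1$. Then $\omega_j$ is continuous, and $|\dot\omega_j|\le C\omega_j^2$ in $j$-units.

\medskip\noindent{\bf(H2)} For $10\le j\le n+J$, in $j$-units, the functions
\[
\Omega_j=\omega_j+\omega_j^{-1}\sup_{\cA_j^4}(w^2+z^2),\qquad \cH_j=\int_{s_j}^t\Gamma\,dt'
\]
satisfy $\int_{I_j}\Omega_j\,dt\le A\log\La$, and $|\cH_j|\le1$ on $\cA_j^4\times I_j$.

\medskip
Note that $\cH_j$ is continuous, by \eqref{Peq}. Let $b=\int_0^tw\,dt'=\log(\rho_0/\rho)$.

\medskip\noindent{\bf(H3)} At each time of each stage $i$, the oscillation of $b$ over $\{\xi\le\ell^{i+3}\}$ is at most $1$.

\medskip
For the inner region we use the cutoffs
\begin{equation}\label{phi}
\phi_j=\frac1{\bar M_j}\int_{\{\xi'\ge\xi\}}\psi_j\,dm,\qquad \psi_j=\psi(\ell^{-2j}\xi^2),\qquad \bar M_j=\int\psi_j\,dm\ge M_j .
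\end{equation}
The function $\phi_j$ equals $1$ on the ball $\cB_j=\{\xi\le\ell^{j+1/2}\}$ and is supported in $\cB_{j-1}$. During stage $i$, in $i$-units, put
\begin{gather*}
\Theta_j=\int\phi_j\frac Pr,\qquad Z_j=\int\phi_j(g^2+\sigma\rho e^2)+\Theta_j^2,\qquad \cD_j^2=\int\phi_j(vg_r^2+\sigma ke_r^2),\\
X_j=(Z_j+\cD_j^2)^{1/2},\qquad \cZ_j=\sup_{t\in\text{stage }i}\Big(Z_j(t)+\int_{t_i}^t\cD_j^2\,dt'\Big).
\end{gather*}
The integral of $X_j^2$ over the stage is at most $2\cZ_j$.

\medskip\noindent{\bf(H4)} For each stage $i$ and $4\le h\le J$, we have $\cZ_{i+h}\le\nu_h:=k^{-1}\La^{-h/2}$.

\medskip\noindent{\bf(H5)} $|b|\le1$ for $\xi\ge\ell^{13}$.

\medskip
Lemmas \ref{core}--\ref{ext} are proved under \eqref{beta} and (H1)--(H5). Together they improve these five conditions.

\subsection{Estimates near the center}

We write $\eta$ for any quantity of the form $\La^{C_K-J/8}$. We take $J$ so large that each $\eta$ below is at most $\sigma^3$.

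\begin{lemma}\label{core}
During stage $i$, in $i$-units, statements {\rm(a)--(c)} hold.

{\rm(a)} On $\{\xi\le\ell^{i+3}\}$,
\begin{equation}\label{dens}
r\sim\ell^{-i}\xi,\qquad r_\xi\sim\ell^{-i},\qquad c\La\sigma r\le\rho\le C\La\sigma^{-1}r^\delta .
\end{equation}
For $i+4\le j\le i+J$, on $\cB_j$,
\begin{equation}\label{ptw}
r^{1/8}(|g|+|w|+|z|)+r^{-1/4}P\le\La^{C_K}X_j,\qquad r^{1/2}|u|\le\La^{C_K}Z_j^{1/2}.
\end{equation}

{\rm(b)} On $\cB_{i+J/2}$ we have $\int_{t_i}^t\sup(r^{-1/4}P)\,dt'\le\eta$ and $\big|\xi\partial_\xi\int_{t_i}^tg\,dt'\big|\le\eta r^{1/4}$.

{\rm(c)} On $\cA^4_{i+J}$ we have $\|e\|_{H^1}+\|g\|_{L^2}+\sup(P+|u|)\le\eta$ and $\int_{t_i}^t\sup(w^2+z^2)\,dt'\le\eta$.

{\rm(d)} For $10\le j\le n+J$, at time $s_j$, in $j$-units and on $\cA_j^4$, we have $r\sim1$, $r_\xi\sim\ell^{-j}$ and
\[
\|e\|_{H^1}+\sup P\le\sigma,\qquad \|g\|_{L^2}\le C,\qquad \int_{\cS_j\cup\cS_{j+1}}g^2\le C\sigma,\qquad \|v_r\|_{L^2}\le\sigma^{-5}.
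\]
\end{lemma}

\begin{proof}
(a) In the original units $r^2r_\xi=\xi^2\exp b$. By (H3), $r/\xi$ and $r_\xi$ are comparable to one function of time, and (H1) for $j=i+4$ identifies it. Hence $\rho\sim\La\ell^{3i}\rho_0/M_i$ in $i$-units, and \eqref{dens} follows from \eqref{arange}. For $r<r'$ in $\cB_j$, the Cauchy-Schwarz inequality and $\delta>\frac34$ give
\begin{gather*}
|g(r)-g(r')|\le\cD_j\Big(\int_r^{r'}\frac{\rho\,ds}{s^2}\Big)^{1/2}\le\La^{C_K}r^{-1/8}\cD_j,\\
|e(r)-e(r')|\le\La^{C_K}r^{-1/2}\cD_j .
\end{gather*}
The means of $|g|$ and $e$ over the outer half of $\cB_j$ are at most $\La^{C_K}Z_j^{1/2}$. This bounds $g$ and $e$, and hence $P$ and $w$. The bounds for $z$ and $u$ follow from $r^2u=\int_0^rw\,dV$.

(b) We use \eqref{ptw} with $j=i+J/2$, for which $\cZ_j^{1/2}\le\eta$ by (H4). This gives the first bound. From $\dot u=-r^2g_m$ we get
\[
\partial_m\int_{t_i}^tg\,dt'=-\Big[\frac u{r^2}\Big]_{t_i}^t-2\int_{t_i}^t\frac{z^2}r\,dt' .
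\]
Along a particle path $r$ changes by a bounded factor during the stage. So the right side is at most $\eta r^{-5/2}$ in modulus. Multiplying by $\xi m_\xi\sim\rho r^3$ gives the second bound.

(c) Only the bounds for $e_r$ and $P$ do not follow at once from (H4) and \eqref{ptw}. On $\cA^5_{i+J}$, during stages $i-1$ and $i$, these same estimates give
\[
\int\sup(|w|+|z|)\,dt\le\eta,\qquad \iint(e_r^2+F^2)\,dt\le\eta^2 .
\]
Here $F$ is quadratic in $(g,w,z)$, and we estimate one factor in $L^\infty_tL^2$ and the other in $L^2_tL^\infty$. Stage $i-1$ has length at least $c$, so it contains a time at which $\|e_r\|_{L^2}\le\eta$. If $i=n_0$ we take $t=0$ instead. Starting \eqref{Er} at that time, we obtain $\|e\|_{H^1}\le\eta$ on $\cA^4_{i+J}$, and therefore $P\le\eta$.

(d) If $s_j=0$, this follows from \eqref{data} for small $\iota$. Otherwise (a) and (c), with $i=j-J$, give everything except the bound for $v_r$. The function $q=\xi\partial_\xi\log v$ satisfies
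\[
\dot q=-Pq+\alpha\rho\,\xi e_\xi-\xi g_\xi .
\]
Let $\|\cdot\|$ be the norm of $L^2(\cA_j^4,d\xi/\xi)$. During a stage $i\le j-J$ we have $r\sim\ell^{j-i}$ on $\cA_j^4$, and $\|\rho\xi e_\xi\|\le\La^{C_K}r^{1/4}\cD_{i+J/2}$. Together with (b), this shows that the stage contributes at most $\eta\ell^{(j-i)/4}$ to each of $\int\sup P\,dt$, $\int\|\rho\xi e_\xi\|dt$ and $\|\int\xi g_\xi dt\|$. These contributions are summable in $i$. Since $\|q(0)\|\le C\sigma^{-3}$, Gronwall's inequality gives $\|q(s_j)\|\le C\sigma^{-3}$. Finally, $v\le\sigma^{-1}$ at time $s_j$.
\end{proof}

The next subsections use the variables with indices $j+1$ and $j+2$ on all of $I_j$. At times not covered by (H1), parts (a) and (c) show that the corresponding $R_i,d_i$ are $\sim1$ in $j$-units, and that $|U_i|,p_i,|g_i|\le\eta$.

\subsection{Reduction to equations for the shells}

\begin{lemma}\label{red}
Let $10\le j\le n+J$. On $I_j$, in $j$-units, the following hold.

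{\rm(a)} On $\cA_j^2$,
\[
\sigma\preceq\rho\preceq\sigma^{-1},\quad P+|u|+\|g\|_{L^2}\preceq1,\quad \iint(vg_r^2+\sigma^2ke_r^2)\,dt\preceq1,\quad |\cH_j|\le\sigma .
\]

{\rm(b)} For $|i-j|\le1$, with errors of norm at most $\sigma^{1/10}$ in $L^1(I_j)$,
\begin{align}
\La\dot U_j&=R_j^2(g_j-g_{j-1})+{\rm error},\label{odeU}\\
\dot E_i&=-g_i\dot V_i-4\mu(R_iU_i^2-R_{i+1}U_{i+1}^2)+{\rm error}.\label{odeE}
\end{align}

{\rm(c)} The function $\varphi_j=\sup_{\cA_j}|g-\bar g|$ satisfies $\|\varphi_j\|_{L^2(I_j)}\le\sigma^{1/10}$, and
\begin{equation}\label{zb}
\sup_{\cA_j}|z|\le C|U_j|+C\int_{\cG_j}|w|+\sigma^{1/10}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$ on $\omega,\Omega,\cH$. Initial values at $s_j$ are bounded by Lemma \ref{core}(d).

{\bf Step 1: first bounds.} On $\cA_j^4$ we have $|w|+|z|\le\Omega$. By (H2), the quantities $r$, $r_\xi$ and $\rho$ change along particle paths by factors between $\La^{-C_A}$ and $\La^{C_A}$. Thus $\sigma\preceq\rho\preceq\sigma^{-1}$, each shell has volume $\preceq\sigma$, and $1/V_i\preceq1$. Each gap has mass $\preceq\sigma$. Define the weight
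\[
W=P-\cH+2\omega,\qquad\text{so that}\quad P+\omega\le W\le P+3\omega .
\]
By \eqref{Peq}, $|\dot W|\le C(P|w|+w^2+z^2+\omega^2)\le C\Omega W$. Hence $W\preceq1$. It follows that $e\preceq\sigma^{-1}$ and that
\[
h(t):=\sup_{\cA_j^4}(W+|g|+|w|+|z|)\quad\text{satisfies}\quad\|h\|_{L^2(I_j)}\preceq1 .
\]

{\bf Step 2: energy estimates.} Let $\chi$ equal $1$ on $\cA_j^3$, vanish outside $\cA_j^4$, and be affine in $m$ in between. Then $|\chi_m|\le1$ and $|\chi_r|\preceq\sigma^{-1}$. From \eqref{Ee} with $\phi=\chi^2$ we get $k\iint\chi^2e_r^2\,dt\preceq\sigma^{-2}$. From \eqref{Eg},
\[
\frac d{dt}\int\chi^2g^2+\int\chi^2vg_r^2\le C\int v\chi_r^2g^2+Ck^2\int\chi^2\rho e_r^2+C\Omega\int\chi^2g^2+Ch^2\int\chi^2|g| .
\]
The first integral on the right equals $\int r^4\chi_m^2g^2dm\preceq h^2$. The second term has time integral $\preceq k\sigma^{-3}\le1$. Gronwall's inequality yields
\begin{equation}\label{gen}
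\sup_t\int\chi^2g^2+\iint\chi^2vg_r^2\,dt\preceq1 .
\end{equation}

{\bf Step 3: heat conduction is negligible.} Put $\tilde g=g+8\mu z$. Then \eqref{rad} gives
\[
\dot e=kv\Delta e-\tilde g(\alpha e-gv)+12\mu z^2v .
\]
Differentiating in $r$ and using $z_r=(w-3z)/r$, we find
\begin{align*}
(\dot v)_r&=\alpha e_r-gv_r+f_1,\\
(\dot e)_r&=k(v\Delta e)_r-\tilde g(\alpha e_r-gv_r)+12\mu z^2v_r+f_2,
\end{align*}
where $|f_1|+|f_2|\preceq\sigma^{-1}h(|g_r|+h)$. We multiply these equations by $W^2v_r$ and $\alpha e_r$. The main terms are
\begin{equation}\label{form}
-\alpha^2\tilde ge_r^2+\alpha(g\tilde g+W^2+12\mu z^2)e_rv_r-gW^2v_r^2 .
\end{equation}
Both $g$ and $\tilde g$ differ from $W$ by at most $C(\omega+|w|+|z|)$. This quantity is at most $C\Omega$, and its square is at most $C\Omega W$. Therefore \eqref{form} is at most
\[
-W(\alpha e_r-Wv_r)^2+C\Omega(e_r^2+W^2v_r^2).
\]
So the large pressure enters only through a term of good sign.

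Now let $\chi$ be as in Step 2, but equal to $1$ on $\cA_j^2$ and supported in $\cA_j^3$. Put $X=\int\chi^2(\alpha e_r^2+W^2v_r^2)$. The commutator of $\partial_r$ with the material derivative, the change of $dV$ and the term with $\dot W$ contribute at most $C\Omega X$ to $\dot X$. Integrating the diffusion term by parts, we get
\[
\dot X+\alpha k\int\chi^2v(\Delta e)^2\le C\Omega X+\sigma^{-2}h(\|\chi g_r\|_{L^2}+h)X^{1/2}+Ck\int v\chi_r^2e_r^2 .
\]
By Steps 1 and 2 and Gronwall's inequality, on $\cA_j^2$,
\[
\sup_t\|(e_r,v_r,P_r)\|_{L^2}\le\sigma^{-C},\qquad \|\Gamma\|_{L^2_tL^2}\le k^{1/2}\sigma^{-C}.
\]
In the variable $\ell^{-j}\xi$, the function $\cH$ therefore has $L^2$ norm at most $k^{1/2}\sigma^{-C}$. By \eqref{Peq},
\[
\cH=P-P(s_j)+\int_{s_j}^t\big(w(P+\alpha g)+4\alpha\mu N\big)dt' .
\]
The $r$-derivative of the integrand is $\preceq h(|g_r|+|P_r|+h)$, so $\cH$ has $H^1$ norm at most $\sigma^{-C}$. By interpolation $|\cH|\le k^{1/4}\sigma^{-C}$. For $K$ large we conclude that $|\cH|\le\sigma$ and $\|\Gamma\|_{L^2_tL^2}\le\sigma$ on $\cA_j^2$.

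{\bf Step 4: the gaps.} We work in $\cA_j^2$ and put $G(t)=1+\|g_m\|_{L^2(dm)}$. Since $\int vg_r^2=\int r^4g_m^2dm$, \eqref{gen} gives $\|G\|_{L^2(I_j)}\preceq1$ and $\|w\|_{L^2}\preceq1$.

On a shell $\cS_i$ the oscillation of $r$ is $\preceq\sigma$. The oscillation of $r^2u$ is at most $\int_{\cS_i}|w|\preceq\sqrt\sigma$. As $|U_i|\le C$, we get $|u-U_i|\preceq\sqrt\sigma$ on $\cS_i$. Integrating $(r^2u)_r=r^2w$ across the gaps gives $|u|\preceq1$ and \eqref{zb}. This completes (a).

Let $[\,\cdot\,]$ denote the outer minus the inner boundary value. We have $\int_{\cG_i}g=\alpha E_i-[r^2u]$, so the mean of $g$ over $\cG_i$ differs from $g_i$ by $\preceq\sqrt\sigma$. Since the gap has mass $\preceq\sigma$,
\begin{equation}\label{gap}
\sup_{\cG_i}|g-g_i|\preceq\sqrt\sigma\,G\qquad(|i-j|\le1).
\end{equation}
We insert these estimates in the identities
\[
M_i\dot U_i=-\int_{\cS_i}r^2g_m\,dm,\qquad
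\dot E_i=-g_i[r^2u]-\int_{\cG_i}(g-g_i)w-4\mu[ru^2]+\frac1\alpha\int_{\cG_i}\Gamma .
\]
This proves (b), with errors $\preceq\sqrt\sigma$ in $L^1(I_j)$. The same identities show that $|g_i|\preceq1$ and $\int_{I_j}|\dot g_i|\,dt\preceq1$.

{\bf Step 5: the shells.} Let $\cS=\{m_-\le m\le m_+\}$ be $\cS_j$ or $\cS_{j+1}$, and let $\hat g=g-\bar g$. By \eqref{geq} and $(r^4)_m=4rv$,
\[
v\dot{\hat g}-(r^4\hat g_m)_m=vf_3,\qquad f_3=f+\Gamma-\dot{\bar g}+4r\bar g_m .
\]
Multiply by $2\vartheta\hat g$, where $\vartheta=(m-m_-)(m_+-m)$, and integrate by parts twice. After dropping $2\int\vartheta r^4\hat g_m^2dm$ from the left side, we obtain
\[
\frac d{dt}\int_\cS\vartheta\hat g^2+2\int_\cS r^4\hat g^2dm\le(m_+-m_-)\sum_\pm(r^4\hat g^2)(m_\pm)+\int_\cS\big((\vartheta w+4r\vartheta_m)\hat g^2+2\vartheta f_3\hat g\big).
\]
The boundary terms are bounded by \eqref{gap}. In the last integral we use Step 3 for the term with $\Gamma$. For the other terms we use $\int_\cS|\hat g|\preceq\sqrt\sigma$; the remaining factors are $\preceq h^2+\sup_\cS|\dot{\bar g}|$, which has time integral $\preceq1$. The initial value of $\int_\cS\vartheta\hat g^2$ is $\preceq\sigma$. Hence $\iint_\cS\hat g^2\,dm\,dt\preceq\sqrt\sigma$. Finally,
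\[
\sup_\cS\hat g^2\le\hat g(m_-)^2+2\|\hat g\|_{L^2(dm)}\|\hat g_m\|_{L^2(dm)},
\]
so $\int\sup_\cS\hat g^2dt\preceq\sigma^{1/4}$. With \eqref{gap}, this proves (c).
\end{proof}

\subsection{The collisions}

Put $\Sigma_j=E_jV_j^\alpha$. Equation \eqref{odeE} can be written as
\begin{equation}\label{Sig}
\dot\Sigma_j=V_j^{\alpha-1}\Big\{\Big(1-\frac{4\mu}3\Big)\dot V_j^2+\frac{4\mu}3R_j^3R_{j+1}^3\Big(\frac{U_j}{R_j}-\frac{U_{j+1}}{R_{j+1}}\Big)^2\Big\}+V_j^\alpha\cdot{\rm error}.
\end{equation}
The expression in braces is nonnegative and at most $C(U_j^2+U_{j+1}^2)$. Also $V_j\sim d_j$ and $p_j=\alpha\Sigma_jV_j^{-\gamma}$.

\begin{lemma}\label{coll}
Let $10\le j\le n+J$. On $I_j$, in $j$-units, the following hold.

{\rm(a)} $\Sigma_j\le C$. If $j>n_0$, then $|U_j|+|R_j-1|+p_j+|g_j|\le C_J/\La$ for $t\le t_{j-1}$.

{\rm(b)} Let $n_0\le j\le n$. The integral of $1/d_j$ over stage $j$ is at most $C\log\La$. During this stage $(U_j,U_{j+1})=(-\beta_j,0)+o(1)$ up to a time $t^-$ at which $d_j=o(1)$. From a time $t^+=t^-+o(1)$ to the end of the stage,
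\begin{equation}\label{elastic}
(U_j,U_{j+1})=-\beta_j\Big(\frac{1-a_j}{1+a_j},\frac2{1+a_j}\Big)+o(1).
\end{equation}
For all $t\ge t^+$ we have $\Sigma_j\ge c$ and $U_j=U_j(t^+)+o(1)$.

{\rm(c)} The bounds in {\rm(H1)} on $U_j,R_j,d_j$ and on the lengths of the stages are strict. If $T=t_{n+1}$, then $t_{n+1}-t_n>c_0$ and $d_n(T)>c_0$ in $n$-units.
\end{lemma}

\begin{proof}
For $t\le t_j$ we have $d_j\ge c_0$, so \eqref{Sig} and \eqref{tau} give $\Sigma_j+|g_j|\le C_J$. If $j>n_0$, then $|U_j(s_j)|\le\eta$, and \eqref{odeU} gives $|U_j|\le C_J/\La$ for $t\le t_{j-1}$. The same bound holds for $U_{j+1}$. Using \eqref{Sig} again, we get the second statement of (a).

After $t_{j-1}$ only a time $C$ remains. Hence, for $j\ge9$,
\begin{equation}\label{Sigb}
\Sigma_j\le C+C\int_{\text{stage }j}d_j^{\alpha-1}dt,
\end{equation}
where the integral is taken up to the current time and is absent if $j<n_0$. We prove (b), and that this integral is at most $C$, by induction on the stage $j$. We will see that the new bound for the integral does not depend on the bound for $\Sigma_{j-1}$, which only affects the $o(1)$ terms. So the constants do not grow with $j$.

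During stage $j$ we have $|g_{j-1}|+|g_{j+1}|\le C$. We drop the index $j$ and write $R',U'$ for $R_{j+1},U_{j+1}$. Up to errors $O(1/\La)$ in $L^1$, \eqref{odeU} and \eqref{odeE} give
\begin{equation}\label{two}
\dot U=\frac{R^2}\La\Big(p-\frac{\dot V}V\Big),\qquad a\dot U'=-\frac{R'^2}\La\Big(p-\frac{\dot V}V\Big),\qquad
\frac d{dt}\Big(U^2+aU'^2+\frac{2E}\La\Big)=0 .
\end{equation}
At time $t_j$ we have $U=-\beta$, $U'=o(1)$, $R'=\ell+o(1)$ and $E\le C$. Also $R=\sqrt\ell$, except that $R=1$ when $j=n_0$.

\emph{The approach.} Let $d_*=\La^{-1/(2\gamma+2)}$. As long as $d\ge d_*$, \eqref{Sigb} gives $\Sigma\le C/d_*$, so $p+|\dot V|/V\le C\La^{1/2}$. The velocities therefore change by $o(1)$ up to the first time $t^-$ with $d=d_*$. During this motion the braces in \eqref{Sig} are at least $c$. Hence $\Sigma\ge c$ from $t^-$ on. Since $E\le C\La$ by \eqref{two}, we get $V\ge c\La^{-1/\alpha}$.

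Write $\dot V/V=\frac d{dt}\log V$ and integrate by parts. For any two times $s<t$ in the stage, \eqref{two} gives
\begin{equation}\label{conv}
\dot d(t)-\dot d(s)=\frac1\La\int_s^t\Big(R^2+\frac{R'^2}a\Big)p\,dt'+O\Big(\frac{\log\La}\La\Big).
\end{equation}
In particular, $\dot d$ is nondecreasing up to $o(1)$.

\emph{The rebound.} By \eqref{two}, the derivative of $U/R^2+aU'/R'^2$ is bounded, up to an error $O(1/\La)$ in $L^1$. On $[t^-,t^-+\sqrt{d_*}]$ we have $R,R'=\ell+o(1)$, and so
\begin{equation}\label{cons}
U+aU'=-\beta+o(1),\qquad \frac a{1+a}(\beta^2-\dot d^{\,2})=\frac{2E}\La+o(1).
\end{equation}
The second relation follows from the first and from the last equation in \eqref{two}.

Let $t'$ and $t''$ be the first times after $t^-$ at which $\dot d=-\beta/2$ and $\dot d=\beta/2$. Since $d>0$, we have $t'-t^-\le Cd_*$. On $[t',\min\{t'',t^-+\sqrt{d_*}\}]$, \eqref{conv} gives $|\dot d|\le\beta/2+o(1)$. By \eqref{cons}, $E\ge c\La$ there, that is, $p/\La\ge c/d$. Then \eqref{conv} shows that the integral of $1/d$ over this interval is at most $C$. Since $d\le d_*+C(t-t')$, the interval has length at most $Cd_*$. Thus
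\[
t''-t^-\le Cd_*,\qquad \int_{t'}^{t''}\frac{dt}d\le C .
\]
Before $t'$ we have $\dot d\le-\beta/2$. After $t''$ we have $\dot d\ge\beta/3$, by \eqref{conv}. Taking $d$ as the variable of integration on these two parts, we get $\int d^{-1}dt\le C\log\La$ and $\int d^{\alpha-1}dt\le C$ over the stage. Hence $\Sigma\le C$.

From $t^+=t''+3d_*/\beta$ on we have $d\ge d_*$. So $E=o(\La)$, and the velocities again change by $o(1)$. By \eqref{cons}, $\dot d(t^+)=\beta+o(1)$, and \eqref{elastic} follows. Outside stages $j-1$ and $j$, the velocity $U_j$ changes by $o(1)$ because of \eqref{odeU}. This proves (a) and (b).

\emph{The geometry.} We neglect errors $O(\varepsilon)+o(1)$. This is legitimate for small $\varepsilon$, because all the final inequalities are strict. The two speeds in \eqref{elastic} are then $1-\ell^2$ and $2-\ell^2$. The full length of stage $j$ is
\[
R_j(t_j)-\ell+\frac{\ell(1-\sqrt\ell)}{2-\ell^2}\in\big(c_0,\,2(1-\ell)\big),
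\]
and at its end $d_j=\ell(1-\sqrt\ell)/(2-\ell^2)>2c_0$. Later, outside a time interval of length $o(1)$, the shell $\cS_{j+1}$ moves inward with speed at least $(2-\ell^2)(1-\ell^2)>1-\ell^2$. So $d_j$ stays above $c_0$. Before $t_j$ we have $d_j\ge\sqrt\ell-\ell>c_0$.

By \eqref{tau}, the total time after $t_j$ is at most $2(1-\ell)/(1-\ell^2)<1.1$. Hence
\[
1\ge R_j\ge\ell-1.1(1-\ell^2)>0.6 .
\]
The last equation in \eqref{two} gives $|U|\le1$ and $|U'|\le a^{-1/2}$. In $(j+1)$-units the latter bound is $\sqrt a/\ell^2<2$. Finally, the shells with $10\le j<n_0$ stay at rest up to $o(1)$, so $d_j\ge1-\ell$ for them. This proves (c).
\end{proof}

\subsection{Improving the a priori assumptions}

\begin{lemma}\label{point}
Let $10\le j\le n+J$. In $j$-units, put $\varpi_j=\sum_{|i-j|\le1}1/d_i$. Then
\begin{equation}\label{wz}
|w|+|z|\le C(\varpi_j+\varphi_j)\qquad\text{on }\cA_j\times I_j .
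\end{equation}
If $i+3\le j\le i+J$, then
\begin{equation}\label{quiet}
\int_{\text{\rm stage }i}\sup_{\cA_j}(P+|w|+|z|)\,dt\le C_J/\La .
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$ on $\varpi,\varphi,\cH$, and work on $\cA_j$. We have $\varpi\ge c$, $|\dot\varpi|\le C\varpi^2$ and $|\bar g-\bar p|\le C\varpi$. Let $\epsilon(t)$ denote functions with $\|\epsilon\|_{L^1(I_j)}\preceq\sigma^{1/10}$. On each particle, $\bar p$ is a fixed convex combination of the $p_i\ge0$. So \eqref{odeE} gives
\[
|\dot{\bar p}|\le C\varpi(\bar p+\varpi)+\epsilon .
\]
Let $Y=P-\cH-\bar p$ and $\bar Y(t)=\sup_{\cA_j}|Y|$. Then $|w-Y|\le C\varpi+\varphi$.

We claim that for every $\vartheta>0$,
\begin{equation}\label{z2}
|z|\le C\vartheta\bar Y+C_\vartheta\varpi+C\varphi,
\end{equation}
with $C_\vartheta$ depending only on $\vartheta,\gamma,\delta$. If $V_j\le\vartheta$, insert the bound for $w$ in \eqref{zb}. If $V_j>\vartheta$, use instead $\int_{\cG_j}|w|\le\alpha E_j+C(|g_j|+\varphi)$ and $\Sigma_j\le C$.

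By \eqref{Peq}, and since $P,|\bar g|\preceq1$,
\[
\dot Y=-(P-\bar g)(P+\alpha\bar g)-4\alpha\mu N-\dot{\bar p}+O(\epsilon).
\]
Consider a point where $|Y|=\bar Y\ge B\varpi$, with $B$ large. There $P-\bar g$ has the sign of $Y$ and modulus at least $\bar Y/2$. Since $P+\bar p\ge\bar Y-1$, we also have $P+\alpha\bar g\ge c(\bar Y+\bar p)$. With \eqref{z2} we obtain, at this point,
\[
\frac d{dt}|Y|\le-c\bar Y(\bar Y+\bar p)+C\vartheta\bar Y^2+C_\vartheta\varpi(\bar Y+\bar p+\varpi)+\epsilon .
\]
Choose $\vartheta$ small and then $B$ large, both depending only on $\gamma$ and $\delta$. The right side is then at most $-\frac c2\bar Y^2+\epsilon\le B\dot\varpi+\epsilon$. The function $\bar Y$ is absolutely continuous, and for almost every $t$ its derivative is that of $|Y|$ at a maximum point. Since $\bar Y(s_j)\le C\sigma$, it follows that $\bar Y\le B\varpi+1$. This proves \eqref{wz}.

Let $j\ge i+3$. Up to the end of stage $i$, Lemma \ref{coll}(a) applies to the indices $j-1,j,j+1$. With \eqref{zb} it gives $|g|+|z|\le C_J/\La+C\varphi$ on $\cA_j$. By \eqref{Peq} and $w=P-g$,
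\[
\frac d{dt}(P-\cH)\le-\frac12P^2+C(g^2+z^2).
\]
Hence $P\le C_J/\La$, and \eqref{quiet} follows.
\end{proof}

The next lemma expresses the shielding of the center by the shells.

\begin{lemma}\label{shield}
The oscillation in {\rm(H3)} is at most $C_J/\La$. In {\rm(H4)} we have $\cZ_{i+h}\le(\ell+o(1))\nu_h$.
\end{lemma}

\begin{proof}
Let $\xi<\xi'\le\ell^{i+3}$. During stage $i$, the difference $b(\xi)-b(\xi')$ changes by at most
\[
C_J\La^{-1}(\ell^{-i}\xi')^{1/4}.
\]
If $\xi'\in\cB_{i+J/2}$, this follows from $\dot b=P-g$ and Lemma \ref{core}(b). Otherwise we also use \eqref{quiet}, and compare with the boundary of that ball. Summing over the present and all earlier stages gives the first statement.

Now fix a stage $i$ and use $i$-units. The function $\phi_{i+3}-\phi_{i+4}$ is supported in $\cA^1_{i+3}$. So Lemma \ref{red}(a) and (H4) give
\[
\cZ_{i+3}\le\sigma^{-C}+C\nu_4\le\nu_3:=k^{-1}\La^{-3/2}.
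\]
Let $j=i+h$ with $4\le h\le J$. We combine \eqref{Eg} and \eqref{Ee}, for $\phi=\phi_j$, with the identity
\[
\dot\Theta_j=\int\frac{\phi_j}r(\alpha F-Pz)-\alpha k\int_0^\infty(\phi_j)_r(re_r+e)\,dr-\alpha k\,e|_{r=0}.
\]
Its last term is nonpositive. The other contributions to $\dot Z_j+2\cD_j^2$ fall into four groups.

(1) By \eqref{phi}, $v(\phi_j)_r=-r^2\psi_j/\bar M_j$. The density has canceled, and $\bar M_j\ge\La/C_J$. Therefore
\[
-2\int v(\phi_j)_rgg_r=-\frac1{\bar M_j}\int\frac{(r^4\psi_j)_r}{r^2}g^2\le\frac{C_J}\La Z_{j-1}.
\]

(2) By \eqref{dens} and the Cauchy-Schwarz inequality, the terms containing $k$ are at most $k^{1/2}\sigma^{-C}X_{j-1}^2\le\La^{-1}X_{j-1}^2$.

(3) Consider the nonlinear terms on $\cB_{j-1}\cap\{\xi\ge\ell^{i+J+1}\}$. Let $h_*(t)$ be the supremum of $P+|w|+|z|$ on this set. There $|f|+|F|\le Ch_*(|g|+|z|)$ and $\rho\ge\sigma$. Also
\[
|z|\le r^{-3}\int_0^r(|g|+P)\,dV\le C_JZ_{j-1}^{1/2}.
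\]
So these terms are at most $C_Jh_*Z_{j-1}$. By \eqref{quiet}, $\int h_*dt\le C_J/\La$.

(4) On $\{\xi\le\ell^{i+J+1}\}$, \eqref{ptw} bounds every quadratic expression in $g,w,z$ by $\La^{C_K}r^{-1/4}X_{i+J}^2$. Since $\rho\ge\sigma r$, all the resulting powers of $r$ are integrable. The nonlinear terms on this ball are thus at most $\La^{C_K}Z_j^{1/2}X_{i+J}^2$.

Integrating in time, we obtain
\[
\cZ_j\le Z_j(t_i)+\frac{C_J}\La\nu_{h-1}+\La^{C_K}\nu_h^{1/2}\nu_J\le Z_j(t_i)+o(1)\nu_h,
\]
because $\La^{C_K}\nu_J^{1/2}\le\eta$.

It remains to bound $Z_j(t_i)$. For $i=n_0$ it tends to zero with $\iota$. For $i>n_0$ put $\tau=\tau_i/\tau_{i-1}$ and $L=L_i/L_{i-1}$. The passage from $(i-1)$-units to $i$-units multiplies the three parts of $Z_j$ by $\tau^2/L^3$, $\tau^3/L^5$ and $\tau^2/L^4$. By \eqref{tau}, each factor is at most $\ell$. Since $\phi_j\le\phi_{j-1}$, (H4) for stage $i-1$ gives
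\begin{equation}\label{restart}
Z_{i+h}(t_i)\le\ell\nu_h .
\end{equation}
This completes the proof.
\end{proof}

\begin{lemma}\label{ext}
In the original units,
\[
\sup_{t\le T}\Big(\|w\|_{L^2(\xi\ge\ell^{12})}+|U_9|+\sup_{\ell^{10}\le\xi\le\ell^6}P\Big)+\int_0^T\sup_{\xi\ge\ell^{12}}(w^2+z^2)\,dt\le C_*\tau_{n_0}^{1/2}.
\]
If $n_0$ is large, {\rm(H5)} holds with $\frac12$ in place of $1$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff that vanishes for $\xi\le\ell^{13}$ and equals $1$ for $\xi\ge\ell^{12}$. By (H5), $\rho\le C_*$ on its support. Put
\[
X=\int\chi^2(g^2+B\rho e^2),\qquad \cD^2=\int\chi^2(vg_r^2+e_r^2).
\]
We take $B=C_*$ so large that the dissipation absorbs the term $k\int\chi^2e_rg_r$ in \eqref{Eg}. On $\cA_{12}$, Lemma \ref{red} bounds $\|g\|_{L^2}$, $e$, $v$, $|u|$ and $|\chi_r|$ by $C_*$. Integrating $r^2N=(ru^2)_r$ over $\{\xi\ge\ell^{13}\}$ gives $3\int z^2\le2\int zw+C_*$. Hence $\|(g,w,z)\|_{L^2}^2\le C_*(1+X)$ on that set. Integration from infinity gives $\sup\chi(|g|+e)\le C_*(1+\cD)$. Now \eqref{Eg} and \eqref{Ee} yield
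\[
\dot X+\tfrac12\cD^2\le C_*(1+X)^2 .
\]
We have $T\le C\tau_{n_0}$, and $\tau_{n_0}\to0$ as $n_0\to\infty$. For small $\iota$ we also have $X(0)\le\tau_{n_0}$. Therefore $X+\int_0^T\cD^2dt\le C_*\tau_{n_0}$.

It follows that the time integrals of $\sup(g^2+P^2+z^2)$ and of $\int F^2$, both taken over $\{\xi\ge\ell^{12}\}$, are at most $C_*\tau_{n_0}$. The bound for $P$ then follows from \eqref{Er}, and the bound for $U_9$ from $|\dot U_9|\le C_*\cD$. On $\cA_{12}$ we have $\int\sup w^2dt\le C_*$, by Step 1 of Lemma \ref{red}. Thus $|b|\le C_*T^{1/2}$ for $\xi\ge\ell^{13}$.
\end{proof}

Let $\cY_n$ be the set of sequences $y$ for which $t_n<T^*$ and \eqref{beta} holds. Every $y$ belongs to $\cY_{n_0}$.

\begin{proposition}\label{step}
If $y\in\cY_n$, then $t_{n+1}<T^*$, conditions {\rm(H1)--(H5)} hold with $T=t_{n+1}$, and
\begin{equation}\label{rec}
\beta_{n+1}=\beta_n(1+\varepsilon y_n)+o(1).
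\end{equation}
On $[0,t_{n+1}]$ we have $\rho\le C_*\min\{1,r^\delta\}$. Moreover, $\beta_{n+1}$ is continuous on $\cY_n$ for the product topology.
\end{proposition}

\begin{proof}
We argue by induction on $n$. First we check (H1)--(H5) for $T=t_n$. For $n=n_0$ they follow from \eqref{data}. For $n>n_0$, the new conditions on stage $n-1$ and on $d_{n-1}$ follow from Lemma \ref{coll}(c), and (H4) follows from \eqref{restart}. The remaining new conditions concern the index $j=n+J$. By Lemma \ref{shield}, the flow map near $\cS_j$ is a dilation up to a relative error $C_J/\La$. With Lemma \ref{coll}(a), this gives $|L_j/L_{j-1}-\ell|\le C_J/\La$ and $d_j=1-\ell+o(1)$. Lemma \ref{core}(c) gives $|U_j|\le\eta$.

Next suppose that the conditions hold for some $T$. We show that all those which can be lost as $T$ increases hold strictly. For (H1), (H3), (H4) and (H5) this is contained in Lemmas \ref{coll}, \ref{shield} and \ref{ext}. For (H2), let $|i-j|\le4$. If $10\le i\le n+J$ and $t\in I_i\cap I_j$, we use \eqref{wz}, the inequality $\varpi_i\le C\omega_j$, and $|\cH_i|\le\sigma$. In all other cases, Lemma \ref{core}(c) or Lemma \ref{ext} shows that $P$ and $\int\sup(w^2+z^2)dt$ are $o(1)$ on $\cA_i$. By \eqref{Peq}, so is $\int\Gamma dt$. Thus $|\cH_j|=o(1)$, and by Lemma \ref{coll}(b),
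\[
\int_{I_j}\Omega_j\,dt\le C\int_{I_j}\omega_j\,dt+1\le C_J+C\log\La .
\]
The last constant $C$ depends only on $\gamma$ and $\delta$. We fix $A=2C$. Then (H2) is strict for large $\La$.

As long as the conditions hold, Lemma \ref{red}(a) and \eqref{tau} give
\[
\rho\le C_*\tau_jL_j^{-2}\le C_*L_j^\delta\qquad\text{on }\cA_j,\quad 10\le j\le n+J .
\]
With \eqref{dens} and (H5), this proves the bound for $\rho$. Also, (H4) and Lemmas \ref{red} and \ref{ext} bound $\|w\|_{L^2(\R^3)}$ by a constant that depends on $n$ but not on $y$ or $T$. The velocity is curl free, so $\|u\|_{L^6}\le C\|w\|_{L^2}$. By Lemma \ref{known}, the solution cannot break down while the conditions hold. A continuity argument now shows that they hold up to $T=t_{n+1}$, and that $t_{n+1}<T^*$.

The unit of velocity is $L_j/\tau_j=\La L_j^2/M_j$. So \eqref{elastic} gives
\[
\beta_{n+1}=\beta_n\,\frac2{1+a_n}\cdot\frac{a_n}{\ell^2}+o(1),
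\]
which is \eqref{rec} by \eqref{aj}.

Finally, we show by induction that $t_{n+1}$ and $\beta_{n+1}$ are continuous. Let $y^l\to y$ in $\cY_n$. Then $\rho_0^l\to\rho_0$ uniformly. Along a subsequence, $t_{n+1}^l$ converges to some $\bar t$. By Lemma \ref{known}, the solutions are uniformly bounded on $[0,t^l_{n+1}]$ in the norms of Definition \ref{def}. In particular, the velocities are equicontinuous. By compactness and uniqueness, the solutions converge locally uniformly on $\R^3\times[0,\bar t)$ to the solution for $y$, and $\bar t<T^*$. Hence the particle paths converge, and so do $R_{n+1}$, $U_{n+1}$ and $L_{n+1}$. It follows that $R_{n+1}\ge\sqrt\ell L_{n+1}$ on $[t_n,\bar t]$, with equality at $\bar t$. Since $U_{n+1}(t_{n+1})<0$, we must have $\bar t=t_{n+1}$. Therefore $\beta_{n+1}^l\to\beta_{n+1}$.
\end{proof}

\subsection{Choice of the masses and end of the proof}

For $n\ge n_0$ and $y\in\cY_n$ put
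\[
\chi_n(y)=\prod_{i=n_0}^n\Big(1-\frac{|\beta_i-1|}\varepsilon\Big),\qquad
\Phi_n(y)=\chi_n(y)\Big(y_n-\frac{\beta_{n+1}-\beta_n}{\varepsilon\beta_n}\Big),
\]
and let both functions vanish outside $\cY_n$. By \eqref{rec}, the second factor in $\Phi_n$ is $o(1)$, so $|\Phi_n|\le1$.

If $\chi_n$ is continuous, so is its product with any bounded function that is continuous on $\cY_n$. We have $\chi_{n_0}=1$ and $\chi_{n+1}=\chi_n\,(1-|\beta_{n+1}-1|/\varepsilon)_+$. By Proposition \ref{step} and induction, all $\chi_n$ and $\Phi_n$ are continuous. Thus $\Phi=(\Phi_n)_{n\ge n_0}$ maps the compact convex set $\prod_{n\ge n_0}[-1,1]$ continuously into itself. By the Schauder-Tychonoff theorem it has a fixed point $y$.

For this $y$ we claim that $\beta_n=1$ for every $n\ge n_0$. This is true for $n_0$. If it is true up to $n$, then $y\in\cY_n$ and $\chi_n(y)=1$. The equation $\Phi_n(y)=y_n$ then says that $\beta_{n+1}=\beta_n$.

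Proposition \ref{step} therefore applies at every stage. By \eqref{tau}, $t_\infty=\lim t_n$ is finite. The solution exists on $[0,t_\infty)$ and satisfies \eqref{rhobd} there.

Let $t$ lie in a stage $n>n_0$. By Lemma \ref{coll}(b), $|U_{n-1}|\ge c$ and $E_{n-1}\ge c$ in $(n-1)$-units. In these units the gap $\cG_{n-1}$ has mass at most $1$. Returning to the original units, we get
\[
\sup_{\cS_{n-1}}|u|\ge c\,\frac{L_n}{\tau_n},\qquad \sup_{\cG_{n-1}}e\ge c\Big(\frac{L_n}{\tau_n}\Big)^2 .
\]
Both sets lie in $\{r\le CL_n\}$, and $L_n\to0$. By \eqref{tau} and (H1), $\tau_n\le C_*L_n^{2+\delta}$ and $t_\infty-t\ge c\tau_n$. These inequalities give \eqref{rates} with $t_\infty$ in place of $T^*$. A strong solution has bounded velocity on compact time intervals, so $T^*=t_\infty$. The proof of Theorem \ref{main} is complete. \qed

\end{document}
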